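\documentclass[a4paper,11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
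\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\begin{document}
\title{Large deviations for the spectra of polynomials\\ in sub-Gaussian Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We establish a joint large deviation principle for the spectra (in the Hausdorff metric), the extreme eigenvalues and the norms of any finite family of self-adjoint polynomials in independent real or complex Wigner matrices. The entries are sub-Gaussian and satisfy one regularity condition at infinity, which we show to be necessary.
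\end{abstract}

\section{Introduction}
The spectrum of a self-adjoint polynomial in independent Wigner matrices converges to that of the same polynomial in free semicircular variables. This is due to Haagerup and Thorbj\o rnsen \cite{HT} for the GUE and to Anderson \cite{Anderson} for general entries. The probability that this convergence fails was first estimated for a single matrix. The large deviation principle (LDP) for the largest eigenvalue of the GOE goes back to \cite{BDG}. Guionnet and Husson \cite{GH,GHk} showed that the Gaussian rate function persists for sharp sub-Gaussian entries, such as Rademacher variables. For other sub-Gaussian laws it changes, because the eigenvector may localize \cite{AGH}. Cook, Ducatez and Guionnet \cite{CDG} proved the full LDP in this regime under further hypotheses on the log-Laplace transform of the entries, including a bounded second derivative.

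For general polynomials in several matrices, the results known to us concern invariant ensembles. Austin \cite{Austin} proved an LDP for tuples of Haar unitaries in a topology that controls all operator norms. Building on \cite{Kron}, Guionnet, Husson and Reker \cite{GHR} treated the GOE and the GUE. They obtained the LDP for the largest eigenvalue and for the norm of one polynomial, and the exponential rate at which the spectra of several polynomials hit prescribed sets. They left open the joint LDP for the norms of several polynomials, which also requires excluding unwanted outliers.

\medskip
We prove this joint LDP, and more generally the joint LDP for the spectra as random compact sets, and we remove the Gaussian hypothesis. In particular, all bounded real entries are covered. The rate function is the least cost of a finite-rank modification of a free semicircular system that has the prescribed spectra. The cost is explicit. It consists of a universal term and two terms that depend on the entry laws, which account for a small atypical submatrix and for finitely many atypical rows.

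\medskip
The proof uses neither linearization nor spherical integrals. We orthonormalize the vectors obtained by applying words in the matrices to a few starting vectors. For one Gaussian matrix this is the tridiagonalization of \cite{Trotter,DE}, and the resulting cost is the coefficient side of the Killip--Simon sum rule \cite{KS,GNR}. Austin \cite{Austin} developed the corresponding method for Haar unitaries. We borrow from his work the ideas that a starting vector can detect outliers at a negligible entropic price, and that finite cost forces a compact perturbation of the free model. The separation of localized and delocalized deviations follows \cite{AGH,CDG}. Han \cite{Han} recently used approximate eigenvector equations, sequential couplings and the Arnoldi iteration for the spectral radius of a matrix with i.i.d.\ entries; Lemmas \ref{lem-explore} and \ref{lem-steer} are related in spirit.

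\subsection{Assumptions on the Model}
We call a centered law $\mu$ on $\R$ \emph{regular} if the two limits
\begin{equation}\label{eq-regular}
\lim_{t\to+\infty}\frac1{t^2}\ln\int e^{tx}\,\mu(dx),\qquad \lim_{t\to-\infty}\frac1{t^2}\ln\int e^{tx}\,\mu(dx)
\end{equation}
exist and are finite. They may differ, and they may vanish. Regular laws are sub-Gaussian. Centered laws that are Gaussian or compactly supported are regular, and so are their finite mixtures and convolutions.

\begin{assumption}\label{assum}
Fix $\beta\in\{1,2\}$, and let $\K=\R$ if $\beta=1$ and $\K=\C$ if $\beta=2$. The tuple $W=(W_1,\dots,W_k)$ consists of self-adjoint matrices in $\K^{N\times N}$, and the variables $\sqrt N\,W_j(a,b)$, $a\le b$, $j\le k$, are independent. Their law is $\mu_j$ if $a<b$ and $\nu_j$ if $a=b$, and it does not depend on $N$. The law $\nu_j$ is regular. Moreover:
\begin{itemize}
\item If $\beta=1$, then $\mu_j$ is regular and has variance $1$.
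\item If $\beta=2$, then under $\mu_j$ the real and imaginary parts are independent, regular and of variance $1/2$, and the imaginary part is symmetric.
\end{itemize}
\end{assumption}

The last condition says that $W_j(a,b)$ and $W_j(b,a)$ have the same law.

\subsection{Main Results}
Fix $p\ge1$ and self-adjoint non-commutative polynomials $P_1,\dots,P_r$ in $k$ variables, with coefficients in $\C^{\ell\times\ell}$ for some $\ell\ge1$. For a bounded self-adjoint operator $Y$, let
\[
\lambda_i(Y)=\sup_{\dim F=i}\ \min_{v\in F,\ \|v\|_2=1}\langle v,Yv\rangle .
\]
For a matrix, this is the $i$-th largest eigenvalue. To a $k$-tuple $T$ of bounded self-adjoint operators we associate
\[
\Sigma(T)=\Big(\Spec P_i(T),\ \lambda_1(P_i(T)),\dots,\lambda_p(P_i(T))\Big)_{1\le i\le r}.
\]
Non-empty compact subsets of $\R$ carry the Hausdorff metric, and $\dist$ denotes the resulting product metric. Let $S=(S_1,\dots,S_k)$ be a free semicircular system.

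\begin{theorem}\label{thm-main}
Under Assumption \ref{assum}, $\Sigma(W)$ satisfies a large deviation principle with speed $N$ and good rate function
\begin{equation}\label{eq-rate}
\cI(\xi)=\lim_{\eps\downarrow0}\ \inf\big\{\cE(T):\ T\text{ is a finite model},\ \dist(\Sigma(T),\xi)<\eps\big\}.
\end{equation}
Finite models and their cost $\cE$ are given in Definition \ref{def-model}. The function $\cI$ vanishes only at $\Sigma(S)$.
\end{theorem}

\begin{corollary}\label{cor}
Let Assumption \ref{assum} hold.
\begin{itemize}
\item[(i)] For arbitrary polynomials $Q_1,\dots,Q_r$, the vector $(\|Q_1(W)\|,\dots,\|Q_r(W)\|)$ satisfies a large deviation principle with speed $N$ and a good rate function.
\item[(ii)] If $P$ is self-adjoint and $r_P=\max\Spec P(S)$, then $\lambda_1(P(W))$ satisfies a large deviation principle with speed $N$ and a good rate function $\cI_P$. This function is infinite below $r_P$, zero at $r_P$ and non-decreasing on $[r_P,\infty)$. It is strictly increasing where it is finite.
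\end{itemize}
\end{corollary}

The compact sets that meet a given closed (resp.\ open) subset of $\R$ form a closed (resp.\ open) family. Thus Theorem \ref{thm-main} also extends the hitting estimates of \cite{GHR} to Wigner matrices. Note that our speed is $N$, while theirs is $\beta N$.

\medskip
It is natural to ask whether sub-Gaussian tails alone would suffice. They do not: condition \eqref{eq-regular} is exactly what is needed.

\begin{theorem}\label{thm-converse}
Let $W_1$ be as in Assumption \ref{assum}, with centered entries whose laws are not assumed regular. Suppose that $\Sigma(W_1,W_2,W_3)$ satisfies a large deviation principle with speed $N$ and a good rate function, for all $p$ and $P_1,\dots,P_r$ and for every pair $(W_2,W_3)$ that is independent of $W_1$ and satisfies Assumption \ref{assum}. Then $W_1$ satisfies Assumption \ref{assum}.
\end{theorem}

For Gaussian matrices, only the universal part $\cJ$ of the cost, defined in \eqref{eq-J}, is needed.

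\begin{proposition}\label{prop-gauss}
For the GOE and the GUE, the infimum in \eqref{eq-rate} may be restricted to finite Jacobi tuples $G$, whose cost is $\beta\cJ(G)$. Consequently, under Assumption \ref{assum}, $\cI$ never exceeds the rate function of the Gaussian ensemble with the same $\beta$.
\end{proposition}

\begin{remark}
The universality found in \cite{GH} fails for polynomials. Take $\beta=1$ and $P=-X_1^2-X_2^2$. For Rademacher entries, the first two columns coincide in both $W_1$ and $W_2$ with probability $4^{-N}$, so that $\cI_P(0)\le\ln4$. For the GOE, a union bound over an $\eps$-net of the sphere gives
\[
\P\big(\lambda_1(P(W))\ge-\eps^2,\ \max_j\|W_j\|\le K\big)\le(3/\eps)^N(C_K\eps)^{2N},
\]
so that $\cI_P(0)=+\infty$.
\end{remark}

The models in \eqref{eq-rate} have finitely many parameters, but we do not bound their number or solve the variational problem. Deviations at speeds larger than $N$ are not studied here.

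\subsection{General Notation}
We write $\|\cdot\|$ for the operator norm, $\|\cdot\|_2$ for the Euclidean or Hilbert--Schmidt norm, and $\|\cdot\|_\infty$ for the largest modulus of an entry. The norm of a tuple is the largest norm of its members. A family of vectors is identified with the matrix that has them as columns. For $A\subset[N]=\{1,\dots,N\}$, $\one_A$ is the indicator vector and $E_A$ the coordinate projection, and $\one_a=\one_{\{a\}}$. The centered Euclidean ball of radius $\rho$ is $\cB(\rho)$. Hilbert spaces are over $\K$ and are complexified when a polynomial is evaluated. Relative entropy is denoted by $\Ent$, and we will use the standard inequality
\begin{equation}\label{eq-ent}
\ln\P(\cA)\ge-\frac{\Ent(\mathbb Q|\P)+\ln2}{\mathbb Q(\cA)}.
\end{equation}

\section{Preliminaries}

\subsection{The Laws of the Entries}
Let $\mu$ be one of the laws $\mu_j,\nu_j$. Set
\[
\Lambda_\mu(z)=\ln\int e^{\re(\bar zx)}\mu(dx),\qquad \psi_\mu(z)=\lim_{t\to+\infty}t^{-2}\Lambda_\mu(tz),
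\]
and let $\Lambda_\mu^*$ and $\kappa_\mu=\psi_\mu^*$ be their Legendre transforms. On the real line, $\psi_\mu(z)=c_\pm z^2$ and $\kappa_\mu(z)=z^2/(4c_\pm)$ for $\pm z>0$, where $c_\pm$ are the limits \eqref{eq-regular}. In the complex case the real and imaginary parts add up. In particular $\psi_\mu$ is differentiable. By the G\"artner--Ellis theorem, if $X$ has law $\mu$, then
\begin{equation}\label{eq-oneentry}
X/\sqrt L\ \text{ satisfies an LDP with speed $L$ and rate function $\kappa_\mu$ as }L\to\infty .
\end{equation}
We have $\Lambda_\mu(z)\le C|z|^2$, and $\Lambda_\mu(z)\le\psi_\mu(z)+\gamma|z|^2/4+C_\gamma$ for every $\gamma>0$. By duality and homogeneity,
\begin{gather}
\Lambda_\mu^*(x)\ge c|x|^2,\qquad\kappa_\mu(x)\ge c|x|^2,\label{eq-coercive}\\
\frac1N\Lambda_\mu^*(\sqrt Nx)\ge\min_y\Big\{\kappa_\mu(y)+\frac{|x-y|^2}\gamma\Big\}-\frac{C_\gamma}N .\label{eq-infconv}
\end{gather}
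Finally, the usual net argument \cite{Vershynin} gives, for $K$ large enough,
\begin{equation}\label{eq-norm}
\P(\|W\|>K)\le e^{-cK^2N}.
\end{equation}

\subsection{Jacobi Tuples}
Given a non-empty, countable, well-ordered set of \emph{roots}, let $\T$ be the forest of words $x=j_n\cdots j_1o$, where $o$ is a root, $n\ge0$ is the length, and $j_1,\dots,j_n\in[k]$. We order words lexicographically according to $(n,o,j_1,\dots,j_n)$. This is a well-order, and $x<y$ implies $jx<jy$. On $\ell^2(\T)$, with basis $(e_x)$, the operators
\[
S_je_x=\begin{cases}e_{jx}+e_y&\text{if }x=jy\text{ for some }y,\\ e_{jx}&\text{otherwise,}\end{cases}
\]
form a direct sum of copies of the Fock representation of $S$, one for each root. We denote this sum by $S$ as well. It is unaffected by a change of orthonormal basis in the span of the roots, applied to the whole trees.

A \emph{Jacobi tuple} is a tuple $G$ of bounded self-adjoint operators on $\ell^2(\T)$ such that
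\[
G_j(y,x)=0\ \text{ for }y>jx,\qquad a_{jx}:=G_j(jx,x)>0 .
\]
It is \emph{finite} if there are finitely many roots and $G-S$ has finitely many non-zero entries. We set
\begin{equation}\label{eq-J}
\cJ(G)=\sum_{j=1}^k\sum_{x\in\T}\Big[\frac14G_j(x,x)^2+\frac12\sum_{x<y<jx}|G_j(y,x)|^2+\frac12\big(a_{jx}^2-1-2\ln a_{jx}\big)\Big].
\end{equation}
Each term is a convex function of one entry and vanishes when $G=S$. Since $a^2-1-2\ln a\ge(a-1)^2$,
\begin{equation}\label{eq-HS}
\sum_j\|G_j-S_j\|_2^2\le4\cJ(G).
\end{equation}

Suppose that there are finitely many roots. A \emph{segment} is a finite initial segment $\X$ of $\T$ that contains all roots. Let $\X^+$ be the set of its other words, and let $\X_j=\{x:jx\in\X\}$. Let $G_j^\X$ be the self-adjoint matrix indexed by $\X$ whose $(y,x)$ entry is $G_j(y,x)$ if $\min(x,y)\in\X_j$, and zero otherwise. The terms of \eqref{eq-J} with $x\in\X_j$ add up to
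\begin{equation}\label{eq-JX}
\cJ_\X(G)=\frac14\sum_j\|G_j^\X\|_2^2-\frac{|\X^+|}2-\sum_{x\in\X^+}\ln a_x .
\end{equation}

\subsection{Finite Models}
We now add the localized deviations. In the following definition, an atom stands for one coordinate of $\K^N$, a block root for a vector carried by about $\sqrt N$ coordinates, and a spread root for a vector carried by all coordinates.

\begin{definition}\label{def-model}
Let $m,q,s\ge0$ with $q+s\ge1$. Let $\T$ have $q$ \emph{block roots} followed by $s$ \emph{spread roots}, which span $\K^q$ and $\K^s$. The basis vectors of an additional space $\K^m$ are called \emph{atoms}. A \emph{finite model} is a tuple on $\K^m\oplus\ell^2(\T)$, given together with a decomposition
\[
T_j=G_j+M_j+R_j+R_j^*,
\]
where $G$ is a finite Jacobi tuple with $G_j(x,y)=0$ whenever $x$ and $y$ are both block roots, $M_j$ is a self-adjoint matrix on $\K^m\oplus\K^q$, and $R_j$ maps $\K^m$ to $\K^s$. With $R=(R_1,\dots,R_k):\K^{km}\to\K^s$, its cost is
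\[
\cE(T)=\beta\cJ(G)+\cC(M)+\cR_m(R^*R).
\]
Here $\cC(M)$ is the infimum of $\cC_t(O^*MO)$ over $t>0$ and over the unitaries $O$ of $\K^m\oplus\K^q$ that fix the atoms, with
\[
\cC_t(M)=\sum_j\Big[\sum_{a\le m}\kappa_{\nu_j}(M_j(a,a))+\sum_{a\le m,\ b>a}\kappa_{\mu_j}(M_j(a,b))+\frac{t^2}2\sum_{a,b>m}\Lambda^*_{\mu_j}\Big(\frac{M_j(a,b)}t\Big)\Big].
\]
Moreover, if $\chi=(\chi_{j,a})\in\K^{km}$ has independent coordinates with $\chi_{j,a}\sim\mu_j$, then
\[
\cR_m(\Gamma)=\sup_{\Theta=\Theta^*}\big\{\Tr(\Theta\Gamma)-\ln\E\,e^{\chi^*\Theta\chi}\big\}.
\]
\end{definition}

The Hanson--Wright bound \cite{Vershynin} states that $\ln\E e^{\chi^*\Theta\chi}\le\Tr\Theta+C\|\Theta\|_2^2$ for $\|\Theta\|\le c$, with constants independent of $m$. Hence, if $\gamma_i$ are the eigenvalues of $\Gamma$,
\begin{equation}\label{eq-HW}
\cR_m(\Gamma)\ge c\sum_i\min\big(|\gamma_i-1|,|\gamma_i-1|^2\big).
\end{equation}
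If $G=S$, $M=0$ and $R$ is an isometry, then $T$ is a direct sum of copies of $S$, each atom being the root of one copy.

Call a tuple $T'$ \emph{free} if $S_j\mapsto T_j'$ extends to a unital $*$-homomorphism of $C^*(S)$. Then $\Spec P_i(T')\subset\Spec P_i(S)$, and so
\begin{equation}\label{eq-absorb}
\Sigma(T\oplus T')=\Sigma(T)\quad\text{whenever}\quad\Spec P_i(S)\subset\Spec_{\rm ess}P_i(T)\ \text{ for all }i.
\end{equation}
The von Neumann algebra of $S$ is diffuse, so $P_i(S)$ has only essential spectrum. A finite model $T$ is a finite-rank perturbation of $0\oplus S$. Therefore $\Spec_{\rm ess}P_i(T)=\Spec P_i(S)$, and \eqref{eq-absorb} applies to it.

\subsection{Ultraproducts and the Two Bounds}
Let $\omega$ be a non-principal ultrafilter. The ultraproduct $\cH$ is the Hilbert space of bounded sequences $(v_N)$, $v_N\in\K^N$, with inner product $\lim_\omega\langle u_N,v_N\rangle$, modulo null sequences. A bounded sequence of self-adjoint tuples $w^{(N)}$ defines a tuple $\bT$ on $\cH$. By functional calculus and the min-max principle,
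\[
\Sigma(\bT)=\lim_\omega\Sigma(w^{(N)}).
\]
Taking sequences of eigenvectors, we see that every point of $\Spec P_i(\bT)$ is an eigenvalue, and that $\lambda_1(P_i(\bT)),\dots,\lambda_p(P_i(\bT))$ have orthonormal eigenvectors. We will also use that $\Sigma$ is Lipschitz for the operator norm on bounded sets of tuples.

The typical behavior of $W$ enters through the next lemma. Part (i) is \cite[Cor.~1]{Anderson}, and the standard proof of part (ii) is recalled in Appendix \ref{app}.

\begin{lemma}\label{lem-typical}
Let Assumption \ref{assum} hold, and let $Q$ be a polynomial with scalar coefficients.
\begin{itemize}
\item[(i)] $\|Q(W)\|\to\|Q(S)\|$ in probability.
\item[(ii)] If $u,v\in\K^N$ are deterministic, bounded in norm, and $\|u\|_\infty\to0$, then
\[
\langle u,Q(W)v\rangle-\langle e_o,Q(S)e_o\rangle\langle u,v\rangle\to0\quad\text{in probability.}
\]
\end{itemize}
\end{lemma}

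The main theorem will follow from these two bounds.

\begin{theorem}\label{thm-bounds}
Let Assumption \ref{assum} hold.
\begin{itemize}
\item[(i)] For $N$ in an infinite set, let $\cA_N$ be a Borel set of self-adjoint tuples of norm at most $K$, with $\frac1N\ln\P(W\in\cA_N)\to-\alpha>-\infty$. Then there are $w^{(N)}\in\cA_N$ and a limit point $\xi$ of $\Sigma(w^{(N)})$ such that $\cI(\xi)\le\alpha$.
\item[(ii)] For every finite model $T$ and every $\eps>0$,
\[
\liminf_{N\to\infty}\frac1N\ln\P\big(\dist(\Sigma(W),\Sigma(T))<\eps\big)\ge-\cE(T).
\]
\end{itemize}
\end{theorem}

\section{Proof of Theorem \ref{thm-bounds}: Upper Bound}\label{sec-UB}
We first bound the probability that finitely many vectors realize prescribed matrix entries. We then select $w^{(N)}\in\cA_N$ that avoids all such events of too small probability, and we extract a finite model from its ultraproduct.

\subsection{The Universal Part of the Cost}
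Fix a segment $\X$ of a forest with block and spread roots, and matrices $G_j^\X$ as above whose entries between block roots vanish. We also allow the \emph{degenerate case} in which $a_x=0$ for the last word $x$ of $\X$. In that case $\cJ_\X(G)=+\infty$, and no vector is attached to this word below.

Let $[N]=A\sqcup B$ with $|A|\le\zeta N$. A family $U=(u_x)_{x\in\X}$ in $\K^N$ is \emph{admissible} if
\begin{itemize}
\item for every block root $x$, $u_x$ is supported on $A$ and $\|u_x\|_\infty\le\zeta$;
\item for every other word $x$, $u_x$ is supported on $B$ and $\|u_x\|_\infty\le C/\sqrt N$.
\end{itemize}
Its defect $\Delta(U)\in\K^{B\times\X^+}$ has the columns
\begin{equation}\label{eq-defect}
\Delta_{jx}(U)=E_B\Big(W_ju_x-\sum_{y\le jx}G^\X_j(y,x)u_y\Big),\qquad x\in\X_j .
\end{equation}
Given deterministic vectors at the roots, let $\Omega$ be the event that $\|E_BWE_B\|\le K$ and that these vectors can be completed to an admissible family with $\|U^*U-\Id\|\le\eta$ and $\|\Delta(U)\|_2\le\eta$.

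\begin{lemma}\label{lem-explore}
For every $L<\beta\cJ_\X(G)$ there is $\eta>0$ with the following property. For every $C$, if $\zeta$ is small enough and $N$ is large enough, then $\P(\Omega)\le e^{-LN}$, uniformly in $A$ and in the vectors at the roots.
\end{lemma}

\begin{proof}
We may assume that $n=|\X^+|\ge1$. Take $\sigma>0$ small and $\eta=\sigma^2$. Constants in $O(\cdot)$ depend only on $G^\X$ and $K$. The terms $o(1)$ vanish as $N\to\infty$ and then $\zeta\to0$, with $\sigma$ and $C$ fixed. We begin with the non-degenerate case.

\smallskip
\underline{\smash{Change of variables}}: For fixed $W$, the map $(u_x)_{x\in\X^+}\mapsto\Delta(U)$ is affine on $\K^{B\times\X^+}$. It is block triangular with diagonal blocks $-a_x\Id$, so its Jacobian is $\prod_xa_x^{\beta|B|}$. On $\Omega$, the inverse of its linear part has norm $O(1)$.

Let $U^\flat$ be a family that realizes $\Omega$. Define $U$ by $\Delta(U)=\Delta(U^\flat)+Y$, where $Y$ is uniform in $\cB(\sigma\sqrt n)$. Each entry of $U-U^\flat$ is a linear form in $Y$ of norm $O(1)$, hence sub-Gaussian with variance $O(1/N)$. So with probability at least $1/2$, $U$ belongs to the deterministic set $\cU$ of families that satisfy $\|U\|_\infty\le\zeta$ and $\|U^*U-\Id\|=O(\sigma)$, and that lie within $O(\sigma)$ of an admissible family with the same roots. Put $\sigma'=\sigma+\sigma^2$ and
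\[
\Omega_U=\{\|\Delta(U)\|_2\le\sigma'\sqrt n,\ \|E_BWE_B\|\le K\}.
\]
By Fubini's theorem,
\[
\tfrac12\,\P(\Omega)\,\vol\cB(\sigma\sqrt n)\prod_xa_x^{-\beta|B|}\le\int_\cU\P(\Omega_U)\,dU .
\]
The integration variable lies in $\cB(\sqrt n+O(\sigma))$. Hence
\begin{equation}\label{eq-ub1}
\P(\Omega)\le2\Big[\Big(\frac{1+O(\sigma)}\sigma\Big)^n\prod_xa_x\Big]^{\beta|B|}\sup_{U\in\cU}\P(\Omega_U).
\end{equation}

\underline{\smash{Tilting}}: Fix $U\in\cU$ and an admissible $U^\flat$ within $O(\sigma)$ of it. Set $D_j=U^\flat G_j^\X(U^\flat)^*$. Since $G_j^\X$ vanishes between block roots, $\sqrt N\|D_j\|_\infty=o(1)$, and the diagonal entries of $D_j$ are $O(C^2/N)$. On $\Omega_U$ we have $\langle u_y^\flat,W_ju_x^\flat\rangle=G_j^\X(y,x)+O(\sigma)$ whenever $x\in\X_j$ and $y$ is not a block root, because $u_y^\flat$ and $u_x^\flat-u_x$ are supported on $B$. Therefore
\[
\Tr(W_jD_j)=\|G_j^\X\|_2^2+O(\sigma)\ \text{ on }\Omega_U,\qquad\|D_j\|_2^2=\|G_j^\X\|_2^2+O(\sigma).
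\]
The expansion $\Lambda_{\mu_j}(z)\sim|z|^2/(2\beta)$ at zero gives
\[
\ln\E\, e^{\frac{\beta N}2\Tr(W_jD_j)}=\frac{\beta N}4\big(\|D_j\|_2^2+o(1)\big).
\]
Let $\widetilde\P$ be the law tilted by $\exp(\frac{\beta N}2\sum_j\Tr W_jD_j)$. Then
\begin{equation}\label{eq-ub2}
\P(\Omega_U)\le\exp\Big(-\frac{\beta N}4\sum_j\|G_j^\X\|_2^2+N\big(O(\sigma)+o(1)\big)\Big)\,\widetilde\P\big(\|\Delta(U)\|_2\le\sigma'\sqrt n\big).
\end{equation}

\underline{\smash{Small balls}}: Fix $j$, and let $V=(u_x)_{x\in\X_j}$ have $d$ columns. We claim that for every deterministic $Y$,
\begin{equation}\label{eq-ub3}
\widetilde\E\exp\Big(-\frac{\beta N}{2\sigma'^2}\|E_BW_jV-Y\|_2^2\Big)\le(\sigma')^{\beta Nd}e^{N(O(\sigma)+o(1))}.
\end{equation}
Let $g\in\K^{B\times d}$ have independent standard Gaussian real coordinates, and let $F=gV^*+Vg^*$. Write the exponential as a Fourier transform in $g$ and take absolute values. This bounds the left side of \eqref{eq-ub3} by
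\[
\E_g\prod_{a<b}\big|\phi_{ab}\big(\sqrt\beta\,F(a,b)/\sigma'\big)\big|,
\]
where $\phi_{ab}$ is the characteristic function of $\sqrt NW_j(a,b)$ under $\widetilde\P$. The tilts are uniformly small, so $|\phi_{ab}(z)|\le\exp(-(1-o(1))|z|^2/(2\beta))$ for $z=o(1)$.

Choose $K_1=K_1(\sigma)$ such that $\|g\|_2^2>K_1N$ has probability at most $\sigma^{\beta Nd}$, and discard this event. The set $J\subset B$ of rows of $g$ with norm larger than $\zeta^{-1/2}$ then has at most $K_1\zeta N$ elements. Let $g'$ and $V'$ be $g$ and $V$ with these rows set to zero. Comparing with $U^\flat$, we get $V'^*V'=\Id+O(\sigma)+o(1)$. For $a,b\notin J$ we have $F(a,b)=O(\sqrt\zeta)$. If $\Pi$ is the projection on $\ran V'$, then
\[
\sum_{a<b,\ a,b\notin J}|F(a,b)|^2=\frac12\|g'V'^*+V'g'^*\|_2^2-o(1)N\ge\big(1-O(\sigma)-o(1)\big)\|\Pi^\perp g'\|_2^2-o(1)N .
\]
For a fixed set $J$ and $c>0$,
\[
\E_g\exp\big(-c\|\Pi^\perp g'\|_2^2/2\sigma'^2\big)\le(\sigma'^2/c)^{\beta d(|B|-|J|-d)/2}.
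\]
Summing over the $e^{o(1)N}$ possible sets $J$ proves \eqref{eq-ub3}.

By Markov's inequality and the independence of the matrices under $\widetilde\P$, the last factor in \eqref{eq-ub2} is at most $(\sqrt e\,\sigma')^{\beta Nn}e^{N(O(\sigma)+o(1))}$. Together with \eqref{eq-ub1} and \eqref{eq-JX}, this gives
\[
\frac1N\ln\P(\Omega)\le-\beta\cJ_\X(G)+O(\sigma)+o(1).
\]

In the degenerate case, change variables only in the first $n-1$ columns of $\Delta$. The last column then moves by $O(\sigma)$. So \eqref{eq-ub1} holds with $n-1$ factors and some $\sigma'\in[\sigma,O(\sigma)]$. The other two steps are unchanged, and we obtain $\frac1N\ln\P(\Omega)\le\beta\ln\sigma+O(1)+o(1)$. In both cases the lemma follows by taking $\sigma$ small.
\end{proof}

\subsection{Choosing the Sequence}\label{sec-tests}
Let $\cA_N$, $K$ and $\alpha$ be as in Theorem \ref{thm-bounds}(i). We use two kinds of events, which we call \emph{tests}. Both include the condition $\|W\|\le K$, and their numerical parameters are rational.

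A test of the first kind has parameters $d,\zeta,L_0$. It is passed if $\|Z^*W_jZ\|_2\ge L_0$ for some $j$ and some isometry $Z\in\K^{N\times d}$ with at most $\zeta N$ non-zero rows. For fixed $Z$, sub-Gaussianity gives $\P(\|Z^*W_jZ\|_2\ge L_0/2)\le C_de^{-cL_0^2N}$, with $c$ independent of $d$. The matrices $Z$ have nets of any fixed mesh whose exponential growth rate tends to zero with $\zeta$. Hence there is $L_0$ such that, for every $d$ and for $\zeta\le\zeta(d)$, this test has probability at most $e^{-(\alpha+1)N}$ for large $N$.

\medskip
A test of the second kind has numerical parameters $m,h,\eps,\delta,\eta,C,\zeta$, a segment $\X$ with $m$ block roots and $s$ spread roots, and matrix parameters $G^\X$, $M$, $\Gamma$ and $\Upsilon$. Here $M_j$ has size $2m$, $\Gamma$ has size $km$, and $\Upsilon\in\K^{(h+km)\times s}$. The test is passed if there exist
\begin{itemize}
\item a partition $[N]=A\sqcup B$ with $|A|\le\zeta N$, and sets $I_1,\dots,I_h\subset B$ with $|I_i|\le\delta N$,
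\item an isometry $Z=(\one_{b_1},\dots,\one_{b_m},z_1,\dots,z_m)$ supported on $A$, with $\|z_i\|_\infty\le\zeta$,
\end{itemize}
such that, with $g=(N^{-1/2}\one_{I_i})_{i\le h}$ and $\Xi=(E_BW_j\one_{b_i})_{j\le k,i\le m}$:
\begin{itemize}
\item[(a)] $\|E_AW_jE_A-ZM_jZ^*\|\le\eps+\eta$ for all $j$;
\item[(b)] $\|\Xi^*\Xi-\Gamma\|\le\eta$;
\item[(c)] $\Omega$ holds with the vectors $z_i$ at the block roots and the columns of $[(g,\Xi)\Upsilon]_C$ at the spread roots.
\end{itemize}
The symbol $[\,\cdot\,]_C$ denotes the entrywise projection on $\{|x|\le C/\sqrt N\}$.

\begin{lemma}\label{lem-test}
Fix all the parameters of a test of the second kind except $\eta,C,\zeta$. Assume that there are at most $e^{\eps N}$ choices for $(I_1,\dots,I_h)$. Suppose that for every $\eta$ there is $C$ such that, for every $\zeta$, the test has probability at least $e^{-(\alpha+\eps)N}$ for infinitely many $N$. Then there are $q\ge m$ and a self-adjoint tuple $M'$ on $\K^m\oplus\K^q$ such that
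\[
\|M'-M\oplus0\|\le6\eps,\qquad\cC(M')+\cR_m(\Gamma)+\beta\cJ_\X(G)\le\alpha+5\eps .
\]
\end{lemma}

\begin{proof}
Let $L<\cR_m(\Gamma)+\beta\cJ_\X(G)$. Take a union bound over $A$, the sets $I_i$, the indices $b_i$, and an $\eta$-net of the allowed $(z_1,\dots,z_m)$. Passing to the net multiplies $\eta$ by a constant. For small $\zeta$ there are at most $e^{2\eps N}$ terms.

In each term, (a) depends on the entries in $A\times A$, and (b) depends on $\Xi$. The $z_i$ vanish at $b_1,\dots,b_m$, so given $\Xi$, condition (c) depends only on the remaining entries. We apply Lemma \ref{lem-explore} to (c). We apply the exponential Chebyshev inequality to (b), noting that $N\Xi^*\Xi$ is a sum of $|B|$ independent copies of $\chi\chi^*$. For $\eta$ small and then $\zeta$ small, we find arbitrarily large $N$ and a pair $(A,Z)$ with
\[
e^{-(\alpha+\eps)N}\le e^{(2\eps-L)N}\,\P\big(\|E_AWE_A-ZMZ^*\|\le2\eps\big).
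\]
In particular $L\le\alpha+3\eps$. So $\cR_m(\Gamma)+\beta\cJ_\X(G)$ is finite, and we may take $L$ equal to this number minus $\eps$.

The last event is a compact convex set of tuples on $\K^A$. By Chebyshev's inequality and the minimax theorem, a random vector with log-Laplace transform $\Lambda$ lies in a compact convex set $\mathcal K$ with probability at most $\exp(-\inf_{\mathcal K}\Lambda^*)$. Thus there is $M''$ on $\K^A$ with $\|M''-ZMZ^*\|\le2\eps$ and
\[
\frac1N\sum_j\Big[\sum_a\Lambda^*_{\nu_j}\big(\sqrt NM_j''(a,a)\big)+\sum_{a<b}\Lambda^*_{\mu_j}\big(\sqrt NM_j''(a,b)\big)\Big]\le\alpha+3\eps-L .
\]
We modify $M''$ twice. First, set its diagonal entries outside $\{b_1,\dots,b_m\}$ to zero. For small $\zeta$ they have modulus at most $3\eps$. Second, replace each entry $x$ in the rows and columns $b_1,\dots,b_m$ by the minimizer $y$ in \eqref{eq-infconv}. Choose $\gamma$ small in terms of $\alpha$ and $\eps$, and $\zeta$ so small that $C_\gamma km\zeta\le\eps$. Then the second change has Hilbert--Schmidt norm at most $\eps$. With $b_1,\dots,b_m$ as atoms and $t=N^{-1/2}$, the resulting tuple satisfies $\cC_t\le\alpha+4\eps-L$. We obtain $M'$ by writing it in an orthonormal basis of $\K^A$ that extends the columns of $Z$.
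\end{proof}

Enumerate all tests whose matrix parameters lie in a fixed countable dense set. Choose $w^{(N)}\in\cA_N$ so that it fails each of the first $N$ tests whose probability is less than $\P(W\in\cA_N)/N$. This is possible by the union bound. An arbitrary test of the second kind with tolerance $\eta$ is contained in an enumerated one, which is in turn contained in the original test with tolerance $2\eta$. We therefore have the following property.
\begin{itemize}
\item[$(\ast)$] If $w^{(N)}$ passes a test for infinitely many $N$, then this test, with $\eta$ doubled if it is of the second kind, has probability at least $e^{-\alpha N-o(N)}$ along these $N$.
\end{itemize}
Let $\bT$ be the ultraproduct of $w^{(N)}$, and let $\xi=\Sigma(\bT)$. This is a limit point of $\Sigma(w^{(N)})$. Fix a rational $\eps\in(0,1)$. It remains to find a finite model $T'$ with
\begin{equation}\label{eq-goal}
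\cE(T')\le\alpha+6\eps,\qquad\dist(\Sigma(T'),\xi)=O(\eps),
\end{equation}
where the constant depends only on $K$ and on the polynomials.

\subsection{The Structure of the Limit}\label{sec-limit}
\underline{\smash{Three kinds of vectors}}: Let $\cH_{\rm sp}\subset\cH$ be the closure of the sequences with $\|v_N\|_\infty=O(N^{-1/2})$, and let $\cH_{\rm loc}=\cH_{\rm sp}^\perp$. A vector of $\cH_{\rm loc}$ is orthogonal to its own restriction to the entries of modulus at most $C/\sqrt N$, so this restriction is null for every $C$. Letting $C$ grow slowly, we see that $\cH_{\rm loc}$ consists of the vectors that have a representative supported on sets $A_N$ with $\lim_\omega|A_N|/N=0$.

We call the vectors $(\one_{b_N})_N$ atoms. Distinct atoms are orthogonal. Let $\cH_{\rm at}$ be their closed span, and let $\cH_{\rm bl}=\cH_{\rm loc}\ominus\cH_{\rm at}$. Vectors of $\cH_{\rm bl}$ satisfy $\lim_\omega\|v_N\|_\infty=0$. We denote the projections on these spaces by $\Pi_{\rm sp},\Pi_{\rm loc},\Pi_{\rm at},\Pi_{\rm bl}$, and we put
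\[
\bM_j=\Pi_{\rm loc}\bT_j\Pi_{\rm loc}.
\]
By $(\ast)$ for tests of the first kind, all finite-dimensional compressions of $\bM_j$ have Hilbert--Schmidt norm at most $L_0$. So $\bM_j$ is a Hilbert--Schmidt operator.

\medskip
\underline{\smash{An invariant subspace that sees the spectrum}}: For each $i$, choose orthonormal eigenvectors of $P_i(\bT)$ for $\lambda_1,\dots,\lambda_p$, and an eigenvector for each point of a finite $\eps$-net of the spectrum. Let $F\subset\cH$ be spanned by the $\ell$ components of all these vectors, or by their real and imaginary parts if $\beta=1$. Let $h=\dim F$. Then
\begin{equation}\label{eq-sees}
\dist(\Sigma(\bT|_H),\xi)\le\eps\quad\text{for every closed $\bT$-invariant $H$ with }F\cap H^\perp=0 .
\end{equation}
Indeed, restriction can only shrink the spectra and lower the $\lambda_i$. Conversely, the projection on $H$ commutes with $\bT$ and is injective on $F$. It therefore maps linearly independent chosen eigenvectors to linearly independent eigenvectors with the same eigenvalues.

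Choose $\delta>0$ so that there are at most $e^{\eps N}$ $h$-tuples of subsets of $[N]$ of size at most $\delta N$. The vectors $(N^{-1/2}\one_{I_N})_N$ with $|I_N|\le\delta N$ span a dense subspace of $\cH_{\rm sp}$. So we can find $h$ of them, $g_1,\dots,g_h$, such that no non-zero vector of $\Pi_{\rm sp}F$ is orthogonal to all of them.

Start with $g_1,\dots,g_h$, the space $\Pi_{\rm loc}F$, the ranges of the $\bM_j$, and an infinite orthonormal sequence in each of $\cH_{\rm at}$ and $\cH_{\rm bl}$. Let $H$ be the smallest closed subspace that contains these, is invariant under the $\bT_j$ and the projections above, and contains every atom that is not orthogonal to it. Then $H$ is separable and $F\cap H^\perp=0$.

Let $\mathbf b_1,\mathbf b_2,\dots$ be the atoms in $H$, let $H_{\rm at}$ be their closed span, and let $R_j=\Pi_{\rm sp}\bT_j|_{H_{\rm at}}$. As block roots we take an orthonormal basis $z_1,z_2,\dots$ of $H\cap\cH_{\rm bl}$. The spread roots come after all of them, and are obtained by applying the Gram--Schmidt procedure to
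\[
g_1,\dots,g_h,\ R_1\mathbf b_1,\dots,R_k\mathbf b_1,\ R_1\mathbf b_2,\dots,
\]
skipping dependent vectors. Let $\T$ be the forest on these roots. Let $f_o$ be the vector at the root $o$, and put $f_{jx}=\Pi_{\rm sp}\bT_jf_x$. By the minimality of $H$, the $f_x$ span a dense subspace of $H\ominus H_{\rm at}$.

\medskip
\underline{\smash{Finite sections}}: Let $\T_m$ be the subforest on $z_1,\dots,z_m$ and on the spread roots that come from the first $h+km$ vectors of the list. Apply the Gram--Schmidt procedure to $(f_x)_{x\in\T_m}$, and stop at the first dependent vector if there is one. Call the resulting vectors $e^m_x$, and put $G^m_j(y,x)=\langle e_y^m,(\bT_j-\bM_j)e_x^m\rangle$. These entries vanish between block roots. Since $y\le x$ implies $jy\le jx$,
\begin{equation}\label{eq-lanczos}
\Pi_{\rm sp}\bT_je_x^m=\sum_{y\le jx}G_j^m(y,x)\,\Pi_{\rm sp}e_y^m,\qquad a^m_{jx}=d^m_{jx}/d^m_x ,
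\end{equation}
where $d_x^m$ is the distance from $f_x$ to the span of its predecessors in $\T_m$. At a word where the procedure stops, we are in the degenerate case.

Let $M^m$ be the compression of $\bM$ to $(\mathbf b_1,\dots,\mathbf b_m,z_1,\dots,z_m)$, and let $\Gamma_m$ be the Gram matrix of $(R_j\mathbf b_i)_{j\le k,i\le m}$. Let $\Upsilon$ express the spread roots of $\T_m$ in terms of the list. Take $m$ so large that $\|\bM-M^m\oplus0\|\le\eps$. Let $\X$ be a segment of $\T_m$ that does not go beyond the stopping word. We claim that for every $\eta$ there is $C$ such that, for every $\zeta$, $w^{(N)}$ passes the test with these parameters for $\omega$-almost all $N$.

To see this, choose orthonormal representatives $Z$ of the $\mathbf b_i$ and $z_i$, $i\le m$, of the form required by the test. Choose them, and representatives of the finitely many vectors $\Pi_{\rm loc}\bT_j\mathbf b_i$ and $\Pi_{\rm loc}\bT_je_x^m$, with supports in common sets $A_N$ such that $\lim_\omega|A_N|/N=0$. In the ultraproduct $E_A\le\Pi_{\rm loc}$, which gives (a). Next, $E_B$ acts as $\Pi_{\rm sp}$ on $\bT_j\mathbf b_i$ and $\bT_je^m_x$, and as the identity on $\cH_{\rm sp}$. This gives (b), and \eqref{eq-lanczos} shows that the family $(e_x^m)$ has zero defect in the limit. Finally, $[v]_C\to v$ as $C\to\infty$ for every $v\in\cH_{\rm sp}$, which gives (c).

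By $(\ast)$ and Lemma \ref{lem-test}, for all large $m$ and all such $\X$ there is $M'$ with
\begin{equation}\label{eq-finitecost}
\|M'-M^m\oplus0\|\le6\eps,\qquad\cC(M')+\cR_m(\Gamma_m)+\beta\cJ_\X(G^m)\le\alpha+5\eps .
\end{equation}

\underline{\smash{Passing to the limit}}: By \eqref{eq-finitecost}, the procedure never stops, and all the $a_x^m$ exceed a positive constant. So $\inf_md_x^m>0$ for every $x$. As $m\to\infty$, the projections on the spans of the predecessors of $f_x$ increase, hence converge strongly. Therefore $e_x^m$ converges to a vector $e_x$. Since $\T$ is well-ordered, $(e_x)_{x\in\T}$ is an orthonormal basis of $H\ominus H_{\rm at}$. The entries of $G^m$ converge to those of a Jacobi tuple $G$, and
\[
\bT_j|_H=G_j+\bM_j+R_j+R_j^*\quad\text{on }H=H_{\rm at}\oplus\ell^2(\T).
\]
Fatou's lemma gives $\cJ(G)<\infty$, so $G-S$ is Hilbert--Schmidt by \eqref{eq-HS}. By \eqref{eq-HW} and \eqref{eq-finitecost}, the number of eigenvalues of $\Gamma_m$ outside a given neighborhood of $1$ is bounded in $m$. So $R^*R-\Id$ is compact.

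\subsection{Truncation}
Reset all but finitely many entries of $G$ to their values in $S$, so as to obtain $G'$ with $\|G-G'\|\le\eps$. Only finitely many trees meet the non-zero entries of $G'-S$. Let $F_0$ be the span of their spread roots. For large $m$ these trees lie in $\T_m$, and $\beta\cJ(G')\le\beta\cJ_\X(G^m)+\eps$ for a suitable $\X$.

Split $R=(R^\le,R^>)$ according to whether the index of the atom is at most $m$. Since $R^*R-\Id$ is compact and $F_0$ has finite dimension, the operators $(R^>)^*R^>-\Id$, $(R^>)^*R^\le$ and $(R^>)^*|_{F_0}$ tend to zero in norm as $m\to\infty$. Project $R^>$ off $F_0$, and let $Q$ be the isometric factor in the polar decomposition of the result. For large $m$,
\[
\ran Q\perp F_0,\qquad\|Q-R^>\|\le\eps,\qquad\|Q^*R^\le\|\le\eps .
\]
Fix such an $m$, and adjoin $km$ new spread roots, each carrying a copy of $S$. This does not change $\Sigma(\bT|_H)$. Indeed, $G-S$ and $\bM$ are compact, so the trees over $z_i$, $i\to\infty$, provide the Weyl sequences needed in \eqref{eq-absorb}. Define
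\[
R'=(\Id-QQ^*)R^\le\ \oplus\ |Q^*R^\le| ,
\]
where the second component takes values in the span of the new roots. Then $R'^*R'=\Gamma_m$ and $\|R'-R^\le\|\le2\eps$, and the finite-dimensional space $F_1=F_0+\ran R'$ is orthogonal to $\ran Q$.

Take $M'$ from \eqref{eq-finitecost}, acting on $\mathbf b_1,\dots,\mathbf b_m,z_1,\dots,z_q$. Replacing $G$, $\bM$ and $R$ by $G'$, $M'$ and $(R',Q)$ changes the tuple by $O(\eps)$ in norm. The new tuple preserves the space spanned by the first $m$ atoms and by the trees over $z_1,\dots,z_q$ and $F_1$. On this space it is a finite model $T'$ with $\cE(T')\le\alpha+6\eps$. On the orthogonal complement it is a direct sum of copies of $S$, because $Q$ is an isometry. Now \eqref{eq-absorb} and \eqref{eq-sees} give \eqref{eq-goal}. This proves Theorem \ref{thm-bounds}(i). \qed

\section{Proof of Theorem \ref{thm-bounds}: Lower Bound}
We have to create the outliers of a given model without creating others. To this end, we couple the modified matrices with typical Wigner matrices, in such a way that the difference has finite rank up to an error that is small in operator norm.

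\subsection{Prescribing the Action on Finitely Many Vectors}
Call a sequence of matrices $Y\in\K^{N\times d}$ \emph{flat} if $\|Y\|_2=O(1)$ and $\|Y\|_\infty=O(N^{-2/5})$. In the next lemma, $W$ denotes a single one of our matrices, with off-diagonal law $\mu$. The construction is a discrete version of the addition of an adapted drift to a Brownian motion, as in \cite{BD}.

\begin{lemma}\label{lem-steer}
Let $V\in\K^{N\times d}$ be deterministic, with $V^*V\to\Id$ and $\|V\|_\infty\le N^{-1/5}$, and write $D(Y)=YV^*+VY^*$. Let $D=D(Y^0)$ with $Y^0$ deterministic and flat, and let $\sigma\in(0,1)$. Then there are a random self-adjoint matrix $W'$, coupled with $W$, and a random flat $Y$ such that:
\begin{itemize}
\item[(i)] $\|W'-W-D(Y)\|\to0$ in probability;
\item[(ii)] $\|(W'-D)V\|_2^2\le d\sigma^2$ with probability tending to one;
\item[(iii)] the entropy of the law of $W'$ relative to that of $W$ is at most
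\[
N\Big(\frac\beta4\|D\|_2^2+\frac{\beta d}2\big(2\sigma^2-1-2\ln\sigma\big)+o(1)\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\theta>0$ and an integer $L$. Put $\tau_l=1-l/L$ and $c_l=1/(\tau_l+\theta)$. Give each pair $a<b$ an independent uniform label in $\{1,\dots,L\}$. Let $\mathsf I^l$ be the adjacency matrix of the pairs with label $l$, and let $W^l=\mathsf I^l\circ W$ be the entrywise product. With probability tending to one, $\|\mathsf I^l-L^{-1}\one\one^T\|=O(\sqrt N)$. Since $\|X\circ(yv^*)\|\le\|X\|\|y\|_\infty\|v\|_\infty$, it follows that, uniformly over flat $Y$ with given constants,
\begin{equation}\label{eq-mask}
\|\mathsf I^l\circ D(Y)-L^{-1}D(Y)\|=O(N^{-1/10}).
\end{equation}
The entries of $\sqrt NW^l$ above the diagonal are independent, centered and sub-Gaussian, with variance $1/L$. So $W^lV$ is flat with probability tending to one. Moreover, in probability,
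\begin{equation}\label{eq-lln}
V^*W^lV\to0,\qquad(DV)^*W^lV\to0,\qquad\Big\|\sum_lb_lW^lV\Big\|_2^2\to\frac dL\sum_lb_l^2\quad(b\in\R^L).
\end{equation}
The first two limits follow from second moments, and the third from the Hanson--Wright inequality. Set
\[
Y^l=Y^0-\sum_{1\le i<l}c_iW^iV,\qquad 1\le l\le L,
\]
where a term is omitted if $\|W^iV\|_2^2>2d$ or $\|W^iV\|_\infty>N^{-2/5}$. Thus $Y^l$ is always flat.

We sample the labels first, and then the entries of $(W,W')$ one label at a time. Given the earlier labels, we treat the pairs $(a,b)$ of label $l$ independently. We draw $\sqrt N(W(a,b),W'(a,b))$ from a maximal coupling of $\mu$ with its exponential tilt of mean $\sqrt ND(Y^l)(a,b)=O(N^{-1/10})$. On the diagonal we put $W'=W$.

Conditionally on the past, the entries of $\sqrt N\,\mathsf I^l\circ(W'-W-D(Y^l))$ above the diagonal are independent and centered, and their fourth moments are uniformly $o(1)$. By Lata\l a's inequality \cite{Latala}, an $N\times N$ matrix with independent centered entries whose fourth moments are at most $\gamma^4$ has expected norm $O(\gamma\sqrt N)$. Together with \eqref{eq-mask}, this proves (i) with $Y=L^{-1}\sum_{l=1}^LY^l$.

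With probability tending to one, $Y=Y^0-\sum_lc_l\tau_lW^lV$. The diagonal of $W$ is negligible, so \eqref{eq-lln} gives $(W'-D)V=\sum_l(1-c_l\tau_l)W^lV+o(1)$. Letting $N\to\infty$ and then $L\to\infty$,
\[
\|(W'-D)V\|_2^2\to\frac dL\sum_l\frac{\theta^2}{(\tau_l+\theta)^2}\to dv,\qquad v:=\frac\theta{1+\theta}.
\]

The tilt with mean $x$ has relative entropy $\Lambda_\mu^*(x)\sim\beta|x|^2/2$ as $x\to0$. By the chain rule and the convexity of relative entropy, the entropy in (iii) is at most
\[
(1+o(1))\frac{\beta N}4\sum_l\E\Tr\big[(\mathsf I^l\circ D(Y^l))D(Y^l)\big]=N\Big(\frac\beta4\|D\|_2^2+\frac{\beta d}{2L}\sum_lc_l^2\tau_l+o(1)\Big).
\]
The equality uses \eqref{eq-mask}, \eqref{eq-lln}, and the fact that $D(Y^l)$ has bounded rank and norm. As $L\to\infty$,
\[
\frac1L\sum_lc_l^2\tau_l\to\int_0^1\frac{\tau\,d\tau}{(\tau+\theta)^2}=v-1-\ln v .
\]
We obtain (ii) and (iii) by choosing $v$ slightly smaller than $\sigma^2$ and then $L$ large.
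\end{proof}

\subsection{Realizing a Finite Model}
Let $T$ be a finite model of finite cost, and let $\eps\in(0,1)$. Choose $t$ and $O$ such that $\widetilde M=O^*MO$ satisfies $\cC_t(\widetilde M)\le\cC(M)+\eps$. Let $A\subset[N]$ consist of the indices $1,\dots,m$, which we identify with the atoms, and of $q$ further disjoint blocks of size $n_1=\lfloor t\sqrt N\rfloor$. Let $B=[N]\setminus A$. Let the columns of $Z_0$ be $\one_1,\dots,\one_m$ and the normalized indicators of the blocks, and put $Z=Z_0O^*$. We treat three independent groups of entries in turn.

\medskip
\underline{\smash{The entries in $A\times A$}}: We claim that
\begin{equation}\label{eq-lb1}
\liminf_{N\to\infty}\frac1N\ln\P\big(\|E_AWE_A-ZMZ^*\|\le\eps\big)\ge-\cC_t(\widetilde M).
\end{equation}
We have $ZMZ^*=Z_0\widetilde MZ_0^*$. It suffices to approximate each of the finitely many submatrices indexed by two atoms or blocks to an arbitrary accuracy $\eta$.

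For two atoms, apply \eqref{eq-oneentry} with $L=N$. For an atom $a$ and a block $b$, require each of the $n_1$ entries to be within $\eta/\sqrt{n_1}$ of $\widetilde M_j(a,b)/\sqrt{n_1}$. By \eqref{eq-oneentry} with $L=N/n_1$, this has probability at least $\exp(-N\kappa_{\mu_j}(\widetilde M_j(a,b))-o(N))$.

For two blocks, put $x=\widetilde M_j(a,b)/t$. For $\gamma<1$, the point $\gamma x$ is interior to the convex hull of the support of $\mu_j$. It is therefore the mean of an exponential tilt, whose entropy is at most $\Lambda^*_{\mu_j}(x)$. Apply this tilt to the independent off-diagonal entries of the submatrix. Their number is asymptotic to $t^2N$, or to $t^2N/2$ if the two blocks coincide. The fluctuations have norm $O(\sqrt{n_1/N})$ in probability. Taking $\gamma$ close to $1$ and using \eqref{eq-ent}, we obtain \eqref{eq-lb1}.

\medskip
\underline{\smash{The rows of the atoms}}: Let $\Xi=(E_BW_j\one_a)_{j\le k,a\le m}$. For every $\eta>0$ there is $C$ such that
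\begin{equation}\label{eq-lb2}
\liminf_{N\to\infty}\frac1N\ln\P\big(\|\Xi^*\Xi-R^*R\|\le\eta,\ \|\Xi\|_\infty\le C/\sqrt N\big)\ge-\cR_m(R^*R)-\eps .
\end{equation}
Indeed, apply the lower bound in Cram\'er's theorem, which requires no exponential moments \cite[Sect.~6.1]{DZ}, to a large fixed number of copies of $\chi\chi^*$ and to the ball of radius $\eta/2$. Choose $C$ so that the restriction $\|\chi\|_\infty\le C$ on these copies retains half of the probability. Then cut $B$ into groups of this size and use the convexity of the ball.

If $\eta$ is small, then on the event in \eqref{eq-lb2} there is a flat isometry $U_{\rm sp}:\K^s\to\K^B$ with $\|\Xi-U_{\rm sp}R\|\le\eps$. To construct it, take a singular value decomposition $R=\sum_i\gamma_iy_ix_i^*$ with $\gamma_i>0$, and send $y_i$ to $\Xi x_i/\gamma_i$. Send an orthonormal basis of $(\ran R)^\perp$ to typical uniform unit vectors, and orthonormalize.

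\medskip
\underline{\smash{The remaining entries}}: Condition on $\Xi$ in this event. Let $\check W$ be the restriction of $W$ to the indices larger than $m$, with the entries in $A\times A$ resampled. It is independent of the two previous groups. Up to a scalar factor tending to one, it satisfies Assumption \ref{assum} in dimension $N-m$. For a tuple $X$ on these indices, set
\[
\Psi(X)_j=X_j+ZM_jZ^*+U_{\rm sp}R_j+(U_{\rm sp}R_j)^* .
\]
Let $\mathcal G$ be the set of $X$ such that
\[
\|X\|\le K,\qquad\|E_AXE_A\|\le\eps,\qquad\dist(\Sigma(\Psi(X)),\Sigma(T))\le\eps,
\]
where $K$ is a large constant depending only on the model. If $\check W\in\mathcal G$ and the event in \eqref{eq-lb1} holds, then $\|W-\Psi(\check W)\|\le3\eps$, and so $\dist(\Sigma(W),\Sigma(T))=O(\eps)$. As $\eps$ is arbitrary, Theorem \ref{thm-bounds}(ii) will follow from the bound
\begin{equation}\label{eq-lb3}
\liminf_{N\to\infty}\frac1N\ln\P(\check W\in\mathcal G)\ge-\beta\cJ(G),
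\end{equation}
uniformly in $\Xi$. The argument below applies to arbitrary sequences of $\Xi$ and $U$, which gives all the uniformity that we need.

Choose $n_0\ge1$ such that the non-zero entries of $G-S$ involve only words of length less than $n_0$. Let $\X^\circ$ be the set of all words of length less than $n_0$, and let $\X$ be the set of words of length at most $n_0$. Then $\X_j=\X^\circ$ and $\cJ_\X(G)=\cJ(G)$. Put $d=|\X^\circ|$ and $n=|\X^+|=kd$.

At the roots we place the last $q$ columns of $Z$ and the columns of $U_{\rm sp}$. Let $\cU$ be the set of $(u_x)_{x\in\X^+}\in\K^{(N-m)\times n}$ whose entries have modulus at most $N^{-2/5}$ and for which the completed family satisfies $\|U^*U-\Id\|\le N^{-1/3}$. A uniform point of $\cB(\sqrt n)$ lies in $\cU$ with probability tending to one. Let $\Delta(U)$ be defined as in \eqref{eq-defect}, with $\check W$ in place of $W$ and without $E_B$. The same triangular change of variables gives, for every $\rho>0$,
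\begin{equation}\label{eq-lb4}
\P(\check W\in\mathcal G)\,\vol\cB(\rho)\prod_{x\in\X^+}a_x^{-\beta(N-m)}\ge\int_\cU\P\big(\check W\in\mathcal G,\ \|\Delta(U)\|_2\le\rho\big)\,dU .
\end{equation}

Fix $U\in\cU$. Let $V=(u_x)_{x\in\X^\circ}$, let $\Pi$ be the projection on $\ran V$, and let $D_j=UG_j^\X U^*$. Then $D_j=D(Y^0_j)$, where the column $x$ of $Y_j^0$ is
\[
\tfrac12G_j(x,x)u_x+\sum_{y>x}G_j(y,x)u_y .
\]
No block root occurs in this sum, so $Y_j^0$ is flat. Apply Lemma \ref{lem-steer} independently to each $\check W_j$. With probability tending to one, the resulting tuple $W'$ has defect at most $\sigma\sqrt n+o(1)$, and
\begin{equation}\label{eq-surgery}
\|W_j'-D_j-\Pi^\perp\check W_j\Pi^\perp\|\le2\sqrt d\,\sigma+o(1),\qquad\|E_AW_j'E_A\|=o(1).
\end{equation}
The first bound holds because $\Pi^\perp D(Y)\Pi^\perp=0$. The second holds because $|A|=O(\sqrt N)$, so that $\|E_A\check WE_A\|\to0$ and $\|E_AY\|\to0$ for flat $Y$.

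We claim that $\Sigma(\Psi(D+\Pi^\perp\check W\Pi^\perp))\to\Sigma(T)$ in probability. Every subsequence has a further subsequence along which the conclusions of Lemma \ref{lem-typical} hold almost surely, for all polynomials and all pairs $u_x,u_y$. Take any ultraproduct along such a realization. By part (i) of that lemma, the limit of $\check W$ is free. By part (ii), the vectors $u_x$, $x\in\X$, are the roots of mutually orthogonal copies of the Fock representation.

Compression by $\Pi^\perp$ isolates each $u_x$ with $x\in\X^\circ$, and splits the rest of its tree into $k$ copies of $S$. It preserves the trees rooted at the words of length $n_0$. After adding $D$, these trees and the isolated vectors carry exactly the tuple $G$. Applying $\Psi$ turns $G$ into $T$. The ultraproduct is thus the direct sum of $T$ and a free tuple, and the claim follows from \eqref{eq-absorb}.

By the claim and \eqref{eq-surgery}, $\P(W'\in\mathcal G)\to1$ for small $\sigma$. Take $\rho=\sigma\sqrt n+o(1)$ in \eqref{eq-lb4}, and bound the integrand from below by \eqref{eq-ent} and Lemma \ref{lem-steer}(iii). The left side of \eqref{eq-lb3} is then at least
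\[
\beta\sum_{x\in\X^+}\ln a_x-\beta n\ln\sigma-\frac\beta4\sum_j\|G_j^\X\|_2^2-\frac{\beta n}2\big(2\sigma^2-1-2\ln\sigma\big)=-\beta\cJ(G)-\beta n\sigma^2 .
\]
Letting $\sigma\to0$ proves \eqref{eq-lb3}, and with it Theorem \ref{thm-bounds}(ii). \qed

\section{Proof of Theorem \ref{thm-main} and Corollary \ref{cor}}

\begin{proof}[Proof of Theorem \ref{thm-main}]
\underline{\smash{The two bounds}}: The lower bound for open sets follows from Theorem \ref{thm-bounds}(ii) and \eqref{eq-rate}. Let $\mathcal F$ be closed, and suppose that $\limsup\frac1N\ln\P(\Sigma(W)\in\mathcal F)=-\alpha>-\infty$. By \eqref{eq-norm}, this upper limit is unchanged if we also require $\|W\|\le K$ for a large $K$. Theorem \ref{thm-bounds}(i), applied along a subsequence, provides $\xi\in\mathcal F$ with $\cI(\xi)\le\alpha$. This is the upper bound.

\smallskip
\underline{\smash{Properties of the rate function}}: The function $\cI$ is lower semicontinuous by construction. By \eqref{eq-coercive}, \eqref{eq-HS} and \eqref{eq-HW}, models of bounded cost have bounded norm. The level sets of $\cI$ are therefore bounded, hence compact. By the same inequalities, a model of small cost is close in norm to one with $G=S$, $M=0$ and $R$ isometric, which is a direct sum of copies of $S$. Since $S$ itself has cost zero, $\cI$ vanishes exactly at $\Sigma(S)$.
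\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Both large deviation principles follow from the contraction principle, since $\|Q(W)\|=\lambda_1((Q^*Q)(W))^{1/2}$. By Theorem \ref{thm-main}, $\cI_P$ vanishes only at $r_P$. It is infinite below $r_P$, because $r_P\in\Spec_{\rm ess}P(T)$ for every finite model $T$.

Given a finite model $T$ and $\tau\in[0,1]$, adjoin $km$ spread roots and define $T^\tau$ by
\[
G^\tau=S+\tau(G-S),\qquad M^\tau=\tau M,\qquad R^\tau=\sqrt\tau\,R\oplus\sqrt{1-\tau}\,\Id_{km}.
\]
By convexity, $\cE(T^\tau)\le\tau\cE(T)$. Moreover $\Sigma(T^0)=\Sigma(S)$ and $\Sigma(T^1)=\Sigma(T)$. The paths $\tau\mapsto T^\tau$ are equicontinuous in norm over models of bounded cost.

Let $r_P<y<x$ with $\cI_P(x)<\infty$. Choose a sequence of models with $\lambda_1(P(T))\to x$ and $\cE(T)\to\cI_P(x)$. By the intermediate value theorem, eventually $\lambda_1(P(T^\tau))=y$ for some $\tau$. By equicontinuity, $\tau\le\tau_0$ for a constant $\tau_0<1$. Hence $\cI_P(y)\le\tau_0\cI_P(x)<\cI_P(x)$.
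\end{proof}

\section{Proof of Theorem \ref{thm-converse}}
We use $W_2$ and $W_3$ to read a single entry of $W_1$ from the spectra. Since the rate function is good, $\P(\|W_1\|\ge K)\le e^{-N}$ for some $K$ and all large $N$. So the entries of $W_1$ are sub-Gaussian.

Let $Y_N=\re W_1(1,2)$. For $x\in\R$, let $\overline s(x)$ and $\underline s(x)$ be the limits as $\eps\downarrow0$ of the upper and lower limits of $\frac1N\ln\P(|Y_N-x|<\eps)$. It suffices to prove that $\overline s\le\underline s$. Indeed, $Y_N$ is exponentially tight, so it then satisfies an LDP \cite[Thm.~4.1.11]{DZ}. By Varadhan's lemma, $\frac1N\ln\E e^{\pm NY_N}$ converges. The log-Laplace transform of a centered law is monotone on each half-line, so the limits \eqref{eq-regular} exist.

Suppose that $\overline s(x)>-\infty$. Let $W_2=\theta D+W_2'$, where $D$ is diagonal with independent centered Gaussian entries of variance $1/N$, and $W_2'$ has zero diagonal and a compactly supported entry law. Let $W_3$ have zero diagonal. Under $\mu_3$, let the real part be a centered and rescaled absolute value of a Gaussian variable, and let the imaginary part be bounded if $\beta=2$. Then $\kappa_{\mu_3}$ is finite exactly on $[0,\infty)$. Put $c_0=1+\kappa_{\mu_3}(1)$. Choose $K\ge1$, independently of $\theta$, such that $W_1$, $W_2'$ and $W_3$ have norm at most $K$ outside an event of probability $e^{N(\overline s(x)-c_0-1)}$. We work outside this event.

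With $\pi=W_2/\theta$, let
\[
P=\pi W_1\pi W_3\pi+\pi W_3\pi W_1\pi+3K^2\pi .
\]
Let $\Phi$ be the largest of three numbers: the distance in norm from $\pi$ to the orthogonal projections of rank two,
\[
\big|\|\pi W_3\pi\|-1\big|,\qquad\text{and}\qquad\big|\tfrac14\big(\lambda_1(P)+\lambda_2(P)-6K^2\big)-x\big| .
\]
This is a continuous function of a suitable $\Sigma$. The assumed LDP therefore implies
\begin{equation}\label{eq-sandwich}
\limsup_{N\to\infty}\frac1N\ln\P(\Phi\le\eps)\le\liminf_{N\to\infty}\frac1N\ln\P(\Phi<2\eps).
\end{equation}
If $\pi$ is replaced by $E_{\{a,b\}}$, the last two numbers become
\[
\big||W_3(a,b)|-1\big|\qquad\text{and}\qquad\big|\re\big(W_1(a,b)\overline{W_3(a,b)}\big)-x\big| .
\]
We have $\|\pi-D\|\le K/\theta$, and we take $\theta$ large in terms of $K$ and $\eps$.

The event $\Phi\le\eps$ holds when $D$, $W_3(1,2)$ and $Y_N$ are close enough to $E_{\{1,2\}}$, $1$ and $x$. So the left side of \eqref{eq-sandwich} is at least $\overline s(x)-c_0$.

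Conversely, if $\Phi<2\eps$, then $D$ is within $O(\eps)$ of some $E_{\{a,b\}}$, and $|W_3(a,b)|=1+O(\eps)$. Outside an event of superexponentially small probability, this forces $W_3(a,b)=1+O(\eps)$, and hence $\re W_1(a,b)=x+O(\eps)$. By a union bound over $(a,b)$ and independence, the right side of \eqref{eq-sandwich} is at most $\max(\underline s(x),\overline s(x)-1)-c_0$ in the limit $\eps\to0$. Thus $\overline s(x)\le\underline s(x)$.

For the imaginary part of $W_1(1,2)$, give $\mu_3$ a bounded real part and a Gaussian imaginary part. Then $W_3(a,b)$ is forced to be close to $\pm\mathrm i$, and the sign is irrelevant because the imaginary part of $W_1(1,2)$ is symmetric. For $W_1(1,1)$, omit $W_3$, use projections of rank one, and read the entry from $\lambda_1(\pi W_1\pi+2K\pi)-2K$. The rest of the argument is the same. \qed

\section{Simplifications for the GOE and the GUE}

\begin{proof}[Proof of Proposition \ref{prop-gauss}]
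Finite Jacobi tuples are the finite models with $m=q=0$, and their cost does not depend on the entry laws. In view of Theorem \ref{thm-bounds}(ii) and the uniqueness of rate functions, it suffices to obtain \eqref{eq-goal} with such a model when $W$ is Gaussian.

Take deterministic linearly independent vectors $f_1,\dots,f_h$ at the roots, put $f_{jx}=W_jf_x$, and apply the Gram--Schmidt procedure along a segment $\X$. When $W_je_x$ is revealed, the compression of $W_j$ to $\{e_y:y<x\}^\perp$ is, by invariance, a Gaussian ensemble independent of the past. As in \cite{Trotter,DE}, the entries $G_j(y,x)$ with $x\in\X_j$ and $x\le y\le jx$ are therefore independent. They are centered Gaussian, of variance $2/(\beta N)$ if $y=x$ and $1/N$ if $x<y<jx$. The variable $\beta Na_{jx}^2$ is chi-squared with $\beta N-O(1)$ degrees of freedom. These entries satisfy an LDP with rate function $\beta\cJ_\X$, so that
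\[
\P(\beta\cJ_\X\ge L)\le e^{-LN+o(N)} .
\]

Let $\mathcal N$ be a union of $1/2$-nets of the unit spheres of $\K^I$, over all $I\subset[N]$ of size $\lceil\delta N\rceil$. For $\delta=\delta(h,\eps)$ small and $N$ large, $|\mathcal N|^h\le e^{\eps N}$. For every $v\in\K^N$ there is $g\in\mathcal N$ with $|\langle g,v\rangle|\ge\sqrt\delta\|v\|_2/2$. In Section \ref{sec-tests}, we now use the following tests: for some linearly independent roots in $\mathcal N$, the procedure stops within $\X$ or yields $\beta\cJ_\X>\alpha+2\eps$. Each has probability at most $e^{-(\alpha+\eps)N+o(N)}$, so $w^{(N)}$ eventually fails it.

Let $F$ and $h$ be as in Section \ref{sec-limit}. Choose $h$ sequences in $\mathcal N$ such that no non-zero vector of $F$ is orthogonal to all of them. They are linearly independent in $\cH$. On the invariant subspace $H$ that they generate, $\bT$ is a Jacobi tuple with $h$ roots and $\beta\cJ\le\alpha+2\eps$. By \eqref{eq-HS}, it is a norm limit of finite Jacobi tuples of no larger cost. We conclude by \eqref{eq-sees}.
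\end{proof}

\appendix
\section{Additional Proofs}\label{app}

\subsection{Proof of Lemma \ref{lem-typical}(ii)}
We may take $Q$ to be a monomial of degree $n$. Expand $\langle u,Q(W)v\rangle$ as a sum over walks of length $n$ in $[N]$, and group the walks by their shape. A walk from $a$ to $b$ carries the weight $N^{-n/2}\bar u_av_b$. When absolute values are summed over the labels of the vertices, a vertex contributes $N$ if it carries no endpoint, $O(\sqrt N)$ if it carries one endpoint, and $O(1)$ if it carries at least two.

In the expectation, every edge must be used at least twice, so a shape has $\nu\le n/2+1$ vertices. Its contribution is $O(N^{\nu-1-n/2})$. Only trees in which every edge is used exactly twice survive. Such walks are closed, and they correspond to the non-crossing pairings of equal letters of $Q$. Their sum is $\langle e_o,Q(S)e_o\rangle\langle u,v\rangle+o(1)$.

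The variance is a sum over pairs of walks that share an edge and together use every edge at least twice. Their union is connected and has $\nu\le n+1$ vertices. If the four endpoints occupy at least two vertices, the contribution of the shape is $O(N^{\nu-3/2-n})$. If they coincide, it is $O(N^{\nu-1-n}\sum_a|u_av_a|^2)$. Both tend to zero, since $\|u\|_\infty\to0$. \qed

\end{document}
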